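# Nilpotent Fundamental Groups Of Complements Of Hypersurface Arrangements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely generated torsion-free nilpotent group embeds in a nilpotent group of the form $\pi_1(\mathbb C^2-C)$, where $C$ is an algebraic curve. For each $c$ we also give a hypersurface in $\mathbb C^{c+1}$ whose complement has a torsion-free nilpotent fundamental group of class exactly $c$, and we compute this group. This disproves Campana's conjecture that nilpotent fundamental groups of quasi-projective varieties have class at most two, up to finite index. The varieties are obtained from complements of toric and hyperplane arrangements by adding exceptional divisors over a few flats. The corresponding question for compact varieties remains open.

## Introduction

### 0.1 Main results

**Definition.** A group is *quasi-projective* if it is the fundamental group of a connected smooth quasi-projective variety over $\mathbb C$. The *rational class* of a finitely generated nilpotent group is the nilpotency class of its quotient by the torsion subgroup.

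The rational class is unchanged on passing to a subgroup of finite index. It is the relevant invariant because every finite group is quasi-projective [Se].

Morgan's model for the complement of a normal crossings divisor gave the first restrictions on quasi-projective groups.

**Theorem 0.1.1** (Morgan [Mo, §§9–10]). *The complex Malcev Lie algebra of a quasi-projective group is the completion of a graded Lie algebra with generators in degrees $1,2$ and relations in degrees $2,3,4$.*

Dupont [Du] and Zakharov [Za] extended the model to more general arrangements of subvarieties. Their results compute the rational homotopy type of a given complement. Much less is known about which types occur. Nilpotent fundamental groups are the basic test, since the model determines such a group up to commensurability.

Theorem 0.1.1 allows nilpotent Lie algebras of class greater than two, and some of these even have quadratic presentations [CT]. Heisenberg groups arise from $\mathbb C^*$-bundles over abelian varieties, and also from projective varieties [Ca], [CT]. To our knowledge, no geometric example of higher rational class has been found.

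**Conjecture 0.1.2** (Campana; see [AC], [Ro]). *A nilpotent quasi-projective group has rational class at most $2$.*

We show that the conjecture is false. For $I\subset[c]=\{1,\dots,c\}$ consider the polynomial
$$f_I=\frac{(1+s)\prod_{i\in I}(1+sw_i)-1}{s},$$
and put
$$X_c=\Big\{(s,w_1,\dots,w_c)\in\mathbb C^{c+1}\ \Big|\ (1+s)\prod_{i=1}^c(1+sw_i)\prod_{I\subset[c]}f_I\neq0\Big\}.$$

**Theorem 0.1.3** (Groups of every class; Theorem 3.2.1). *For $c\ge1$ we have*
$$\pi_1(X_c)\simeq M_c\rtimes\mathbb Z^{c+1},\qquad M_c=\bigoplus_{J\subset[c]}\mathbb Z[t]/(t-1)^{|J|}\cdot e_J,$$
*where the basis $u_0,\dots,u_c$ of $\mathbb Z^{c+1}$ acts $\mathbb Z[t]$-linearly by*
$$u_0e_J=te_J,\qquad u_ie_J=e_J+(t-1)e_{J\cup\{i\}}\quad(i\ge 1).$$
*This group is torsion-free and nilpotent of class exactly $c$.*

See Example A.1 for $c=2,3$.

These groups are metabelian, so one might hope to save the conjecture by bounding the derived length instead. Our main result rules out every restriction of this kind. Let $UT_n(\mathbb Z)$ be the group of upper unitriangular integer matrices.

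**Theorem 0.1.4** (The main theorem; Theorem 4.4.1). *For $n\ge2$ there is an explicit hypersurface in $\mathbb C^d$, $d=n+2^{n-1}-1$, whose complement $Y_n$ has the following properties:*

1. *$\pi_1(Y_n)$ is nilpotent of class $n-1$;*
2. *$\pi_1(Y_n)$ contains $UT_n(\mathbb Z)$.*

*Consequently every finitely generated torsion-free nilpotent group embeds in one of the nilpotent groups $\pi_1(Y_n)$.*

**Remark 0.1.5.** One cannot replace the embedding by an isomorphism, since Theorem 0.1.1 excludes free nilpotent groups of large class. Our varieties are not compact, and we do not decide whether a nilpotent Kähler group can have rational class greater than two.

Both proofs start from the complement $U$ of an arrangement in which the meridians of certain hypersurfaces generate mutually commuting normal subgroups. We add to $U$ an exceptional divisor over the intersection of these hypersurfaces. This kills a product of their meridians, and forces each of the normal subgroups to become abelian.

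Long commutators survive because finite differences annihilate polynomials. For instance, the monodromy of the polylogarithm $\mathrm{Li}_c(z)$ around $z=1$ is a multiple of $\log^{c-1}z$. Hence the alternating sum
$$\sum_{I\subset[c]}(-1)^{|I|}\,\mathrm{Li}_c\Big(y\prod_{i\in I}x_i\Big)$$
has no monodromy around the exceptional divisor over the point $y=x_1=\dots=x_c=1$. For Theorem 0.1.4 we apply the same principle to the Knizhnik–Zamolodchikov connection, taking one difference for each way of dividing $n$ points into two groups.

The closest earlier work supports the conjecture. Aguilar Aguilar and Campana [AC] study nilpotent quotients through the quasi-Albanese map. Rogov [Ro] proves the conjecture when a higher Albanese map of order at least three is dominant. Shimoji [Sh1], [Sh2] examines the Hodge-theoretic constraints for particular classes of nilpotent groups.

Several of our ingredients have classical sources. The commutation lemma is a fibration argument in the tradition of Zariski, Oka–Sakamoto [OS] and Nori [No]. Nilpotent quotients arise in a related way for subdirect products of free groups [BHMS]. Groups generated by elements with abelian normal closures go back to Milnor [Mi], and the Lie algebra $\mathfrak h$ of §4.3 is a variant of the one used for link homotopy in [BN]. For the two connections see [BD] and [Ko]. The use of parallelepipeds is suggested by the cubes of Host and Kra [HK].

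### 0.2 Applications

By taking plane sections we obtain examples in the most classical setting.

**Theorem 0.2.1** (Theorem 5.1.1). *For every $c$ there is an algebraic curve $C\subset\mathbb C^2$ such that $\pi_1(\mathbb C^2-C)$ is torsion-free and nilpotent of class $c$. Every finitely generated torsion-free nilpotent group embeds in a nilpotent group of the form $\pi_1(\mathbb C^2-C)$.*

For general varieties the assumption on torsion can be dropped.

**Theorem 0.2.2** (Theorem 5.2.1). *Every finitely generated nilpotent group embeds in a nilpotent quasi-projective group. The same holds with "virtually nilpotent" in both places.*

The first cohomology of a hypersurface complement has weight two. Conjecture 0.1.2 also fails when $H^1$ has weight one, as it does for a compact variety.

**Theorem 0.2.3** (Theorem 5.3.1). *There is a smooth quasi-projective threefold whose $H^1$ is pure of weight one and whose fundamental group is torsion-free and nilpotent of class $3$.*

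### 0.3 Organization of the work

Section 1 collects facts on meridians, nilpotent groups and flat connections. Section 2 proves the commutation lemma and describes the effect of adding an exceptional divisor. Theorem 0.1.3 is proved in Section 3 and Theorem 0.1.4 in Section 4. These two sections are independent of each other. Section 5 contains the applications, and Appendix A works out small cases.

### 0.4 Notation, conventions and terminology

1. We write $[g,h]=ghg^{-1}h^{-1}$. Longer commutators are left-normed, so $[g_1,g_2,g_3]=[[g_1,g_2],g_3]$. The same applies to Lie brackets.
2. The lower central series is $\gamma_1G=G$, $\gamma_{k+1}G=[\gamma_kG,G]$. Class $c$ means $\gamma_cG\ne1=\gamma_{c+1}G$.
3. $\langle\langle g\rangle\rangle$ is the normal closure of $g$.
4. $\Delta\subset\mathbb C$ is a small disc centred at $0$.

## 1 Preliminaries

This section recalls standard material and gives a criterion for recognizing $UT_n(\mathbb Z)$ inside a group.

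### 1.1 Meridians

Let $D$ be a closed analytic hypersurface in a connected complex manifold $Y$. Take a small disc transverse to $D$ at a smooth point, and join its boundary to the base point by a path in $Y-D$. The resulting element of $\pi_1(Y-D)$ is a *meridian* of the irreducible component through that point.

**Proposition 1.1.1** (see [No, §1], [Di, Ch. 4]).

1. *Removing a proper closed analytic subset $Z$ gives a surjection $\pi_1(Y-Z)\to\pi_1(Y)$.*
2. *The meridians of an irreducible component of $D$ form one conjugacy class.*
3. *The kernel of $\pi_1(Y-D)\to\pi_1(Y)$ is generated by the meridians.*

**Theorem 1.1.2** (Zariski; Hamm–Lê [HL]). *Let $D\subset\mathbb C^d$, $d\ge2$, be an algebraic hypersurface and $\Pi$ a generic affine plane. Then $\pi_1(\Pi-D)\to\pi_1(\mathbb C^d-D)$ is an isomorphism.*

### 1.2 Unitriangular groups

**Theorem 1.2.1** (see [Sg, Chs. 1 and 5]). *A finitely generated nilpotent group is residually finite and has finite torsion subgroup. If it is torsion-free, it embeds in some $UT_n(\mathbb Z)$.*

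**Lemma 1.2.2.** *Let $a_1,\dots,a_{n-1}$ be elements of a group $G$ such that*

1. *each $\langle\langle a_i\rangle\rangle$ is abelian;*
2. *$[a_i,a_j]=1$ for $|i-j|\ge2$;*
3. *$[a_1,\dots,a_{n-1}]$ has infinite order.*

*Then they generate a subgroup isomorphic to $UT_n(\mathbb Z)$.*

*Proof.* The group $UT_n(\mathbb Z)$ is presented by the elementary matrices $E_{ij}$, $i<j$, with relations
$$[E_{ij},E_{jk}]=E_{ik},\qquad [E_{ij},E_{kl}]=1\quad(j\ne k,\ i\ne l).$$
We check these relations for $g_{ij}=[a_i,\dots,a_{j-1}]$.

The element $g_{ij}$ lies in $\langle\langle a_r\rangle\rangle$ for $i\le r<j$. So $g_{ij}$ and $g_{kl}$ commute by (1) if the intervals $[i,j)$ and $[k,l)$ meet. They commute by (2) if $j<k$ or $l<i$.

The relation $[g_{ij},g_{jk}]=g_{ik}$ holds by definition for $k=j+1$. Assume it for some $k$, and put $x=g_{ij}$, $y=g_{jk}$, $z=a_k$. Write the abelian group $\langle\langle a_j\rangle\rangle\ni y$ additively, with $G$ acting by conjugation. Since $x$ and $z$ commute,
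$$[x,[y,z]]=(x-1)(1-z)y=(1-z)(x-1)y=[[x,y],z].$$
This is the relation for $k+1$.

We obtain a homomorphism $UT_n(\mathbb Z)\to G$. By (3) it is injective on the centre, which is generated by $E_{1n}$. A nontrivial normal subgroup of a nilpotent group meets the centre nontrivially, so the homomorphism is injective. $\square$

### 1.3 Flat connections

**Lemma 1.3.1.** *Let $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_m$ be a finite-dimensional graded complex Lie algebra. Let $\omega$ be a closed $\mathfrak g_1$-valued $1$-form on a connected manifold $Y$, with $[\omega,\omega]=0$. If $a_1,\dots,a_m\in\pi_1(Y)$ satisfy*
$$\Big[\int_{a_1}\omega,\dots,\int_{a_m}\omega\Big]\neq0,$$
*then $[a_1,\dots,a_m]$ has infinite order.*

*Proof.* The form defines a flat connection. Its monodromy $h\colon\pi_1(Y)\to\exp\mathfrak g$ satisfies $\log h(a)\equiv\int_a\omega$ modulo $\mathfrak g_{\ge2}$. By the Baker–Campbell–Hausdorff formula, $\log h([a_1,\dots,a_m])$ equals the displayed bracket. The group $\exp\mathfrak g$ is torsion-free. $\square$

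## 2 Arrangements

Here we show that commutation between meridians can be read off from the flats of codimension two. We treat linear, toric and elliptic arrangements together.

### 2.1 The commutation lemma

Let $\mathbb A$ be the additive group $\mathbb C$, the group $\mathbb C^*$, or an elliptic curve. Let $\chi_1,\dots,\chi_m\in\mathbb Z^d$ be primitive vectors, no two of them proportional. Each defines a homomorphism $\mathbb A^d\to\mathbb A$ whose kernel $D_i$ is a connected smooth hypersurface. Put $U=\mathbb A^d-\bigcup_iD_i$. Let $N_i\subset\pi_1(U)$ be the normal subgroup generated by the meridians of $D_i$.

**Definition 2.1.1.** A *triangle* is a linearly dependent set of three of the vectors $\chi_k$. We denote by $V_i\subset\mathbb Q^d$ the span of $\chi_i$ and of all triangles containing it.

**Lemma 2.1.2.** *If $\chi_j\notin V_i$, then $[N_i,N_j]=1$.*

*Proof.* Choose a primitive $v\in\mathbb Z^d$ orthogonal to $V_i$ but not to $\chi_j$. After a change of coordinates in $GL_d(\mathbb Z)$ we have $\mathbb A^d=B\times\mathbb A$, where the last factor is the subgroup defined by $v$. Let $\mathrm{pr}$ be the projection to $B$.

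Call $k$ *vertical* if $\langle\chi_k,v\rangle=0$, and *horizontal* otherwise. Thus $i$ is vertical and $j$ is horizontal. For vertical $k$ we have $D_k=D_k'\times\mathbb A$, with $D'_k\subset B$ an irreducible hypersurface. For horizontal $k$ the map $D_k\to B$ is a finite covering.

Let $Z\subset B$ be the union of the hypersurfaces $D'_k$ for vertical $k\ne i$, and of the hypersurfaces $\mathrm{pr}(D_k\cap D_l)$ for distinct horizontal $k,l$. We claim that $D'_i\not\subset Z$. Otherwise a component of some $D_k\cap D_l$, with $k,l$ horizontal, lies in $D_i$. Then $\{\chi_i,\chi_k,\chi_l\}$ is a triangle. So $\chi_k\in V_i$ and $k$ is vertical, a contradiction.

Over $B-Z$ the horizontal hypersurfaces are disjoint finite coverings. Their complement $W\to B-Z$ is therefore a locally trivial bundle. Its fibre $\Phi$ is $\mathbb A$ minus a finite set.

The restriction of this bundle to $B-(Z\cup D_i')$ is a Zariski open subset $U^\circ$ of $U$. The image of $\pi_1(\Phi)$ is normal in $\pi_1(U^\circ)$, and $\pi_1(U^\circ)$ maps onto $\pi_1(U)$. Hence the image $P$ of $\pi_1(\Phi)$ in $\pi_1(U)$ is normal. It contains a meridian of $D_j$, so $N_j\subset P$.

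Now take a small disc $\Delta\subset B-Z$ meeting $D'_i$ transversally at its centre. The bundle $W$ is trivial over $\Delta$, so $U$ contains a copy of $(\Delta-\{0\})\times\Phi$. The loop $\partial\Delta\times\{\mathrm{pt}\}$ is a meridian of $D_i$ and commutes with $\pi_1(\Phi)$. The centralizer of the normal subgroup $P$ is normal, so it contains $N_i$. $\square$

### 2.2 Killing a diagonal loop

**Definition 2.2.1.** Let $I\subset[m]$. Consider a holomorphic disc $\delta\colon\Delta\to\mathbb A^d$ such that $\delta(0)\in D_i$ exactly for $i\in I$, and which is transverse to each of these $D_i$ at $0$. The image of a small circle around $0$, joined to the base point, is a *diagonal loop* for $I$.

**Lemma 2.2.2.** *A diagonal loop for $I$ is a product of meridians, one for each $D_i$ with $i\in I$.*

*Proof.* Shrink the disc, and translate it by a generic element of $\mathbb A^d$ close to the identity. Its boundary changes by a homotopy in $U$. The new disc misses all the intersections $D_k\cap D_l$, which have complex codimension two. It meets each $D_i$ with $i\in I$ once, transversally, and it misses the other hypersurfaces. Its boundary is a product of loops around these intersection points. $\square$

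**Proposition 2.2.3.** *Assume that $\chi_j\notin V_i$ for all distinct $i,j\in I$. Let $\mu$ be a diagonal loop for $I$. Then the image of $\prod_{i\in I}N_i$ in $\pi_1(U)/\langle\langle\mu\rangle\rangle$ is abelian.*

*Proof.* Write $\bar N_i$ for the image of $N_i$. By Lemma 2.1.2 the groups $\bar N_i$, $i\in I$, commute pairwise. By Lemma 2.2.2, the relation $\mu=1$ places a meridian of $D_i$ in the normal subgroup $\prod_{j\in I-\{i\}}\bar N_j$. This subgroup therefore contains $\bar N_i$. It also centralizes $\bar N_i$, so $\bar N_i$ is abelian. $\square$

## 3 The cubical arrangement

We first apply Proposition 2.2.3 to an arrangement without triangles. The fundamental group is then determined by a homology computation.

### 3.1 The module of meridians

Let $\mathbb A=\mathbb C/L$ be $\mathbb C^*$ or an elliptic curve, so that $L\simeq\mathbb Z$ or $\mathbb Z^2$. For $I\subset[c]$ put $\chi_I=(1,\mathbf 1_I)\in\mathbb Z^{c+1}$, where $\mathbf 1_I$ is the indicator vector of $I$. These vectors define hypersurfaces $D_I\subset\mathbb A^{c+1}$ with complement $U$.

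**Definition 3.1.1.** The variety $X_c(\mathbb A)$ is the blow-up of $\mathbb A^{c+1}$ at the identity, minus the strict transforms of all the $D_I$.

Write $t^\lambda$ for the element $\lambda\in L$ in the group ring $\mathbb Z[L]$, and $\mathfrak a$ for the augmentation ideal. Let $F$ be the ring of $\mathbb Z[L]$-valued functions on the set of subsets of $[c]$. It has a $\mathbb Z[L]$-basis $e_J$, $J\subset[c]$, where $e_J(I)=1$ if $J\subset I$ and $e_J(I)=0$ otherwise. We have $e_Je_{J'}=e_{J\cup J'}$, and we abbreviate $e_{\{i\}}$ to $e_i$.

**Proposition 3.1.2.** *There is an exact sequence*
$$1\to M\to\pi_1(X_c(\mathbb A))\to L^{c+1}\to1,\qquad M=\bigoplus_{J\subset[c]}\mathbb Z[L]/\mathfrak a^{|J|}\cdot e_J.$$
*An element $(\lambda_0,\dots,\lambda_c)$ acts on $M$ as multiplication by*
$$t^{\lambda_0}\prod_{i=1}^c\big(1+(t^{\lambda_i}-1)e_i\big).\tag{3.1.3}$$

*Proof.* The complement of $U$ in $X_c(\mathbb A)$ is a dense open part of the exceptional divisor. A disc through the identity along the first coordinate axis is transverse to every $D_I$. It lifts to a disc in $X_c(\mathbb A)$ transverse to the exceptional divisor. By Proposition 1.1.1,
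$$\pi_1(X_c(\mathbb A))=\pi_1(U)/\langle\langle\mu\rangle\rangle,$$
where $\mu$ is a diagonal loop for the whole arrangement.

The kernel of $\pi_1(U)\to L^{c+1}$ is $N=\prod_IN_I$. No three vertices of a cube are collinear, so there are no triangles. By Proposition 2.2.3 the group $M=N/\langle\langle\mu\rangle\rangle$ is abelian. It is thus the quotient of $N^{ab}$ by the $\mathbb Z[L^{c+1}]$-submodule generated by $\mu$.

The group $N$ is the fundamental group of the preimage $\tilde U\subset\mathbb C^{c+1}$ of $U$. This is the complement of the locally finite family of hyperplanes
$$H_{I,\lambda}=\{\chi_I=\lambda\},\qquad I\subset[c],\ \lambda\in L.$$
Their meridians generate $N^{ab}=H_1(\tilde U)$. They are independent, as one sees by integrating the forms $d\log(\chi_I-\lambda)$.

Identify $N^{ab}$ with $F$ by sending the meridian of $H_{I,\lambda}$ to the function equal to $t^\lambda$ at $I$ and to $0$ elsewhere. The deck transformation $(\lambda_0,\dots,\lambda_c)$ adds $\lambda_0+\sum_{i\in I}\lambda_i$ to $\lambda$. So it acts by (3.1.3). Up to a deck transformation, the class of $\mu$ is the sum of the meridians of the $H_{I,0}$, which is $1\in F$.

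The submodule generated by $1$ is the subring generated by the elements (3.1.3). Equivalently, it is the subring generated by $\mathbb Z[L]$ and the sets $\mathfrak ae_i$. This subring contains $\bigoplus_J\mathfrak a^{|J|}e_J$. The latter is itself a subring, because $|J\cup J'|\le|J|+|J'|$, and it contains the generators. So the two coincide, and $M$ is as stated. $\square$

**Corollary 3.1.4.** *The group $G=\pi_1(X_c(\mathbb A))$ is torsion-free and nilpotent. For $k\ge0$ we have $[G,\mathfrak a^kM]=\mathfrak a^{k+1}M$, and $\mathfrak a^kM=0$ exactly when $k\ge c$.*

*Proof.* Each $\mathbb Z[L]/\mathfrak a^r$ is free abelian of finite rank, so $G$ is torsion-free. The elements (3.1.3) are congruent to $1$ modulo $\mathfrak aF$, and they include all the $t^{\lambda_0}$. This gives the commutator formula. The last assertion is read off from the summand $J=[c]$. Nilpotency follows since $G/M$ is abelian. $\square$

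### 3.2 The toric case

**Theorem 3.2.1.** *The group $\pi_1(X_c)$ is the semidirect product $M_c\rtimes\mathbb Z^{c+1}$ of Theorem 0.1.3. It is torsion-free and nilpotent of class exactly $c$.*

*Proof.* Take $\mathbb A=\mathbb C^*$ and use coordinates $(y,x_1,\dots,x_c)$, so that $D_I=\{y\prod_{i\in I}x_i=1\}$. In the blow-up, the complement of the strict transform of $D_\emptyset=\{y=1\}$ is the chart
$$y=1+s,\qquad x_i=1+sw_i.$$
In this chart the strict transform of $D_I$ is $\{f_I=0\}$. Hence $X_c(\mathbb C^*)=X_c$. Since $\mathfrak a=(t-1)$, Proposition 3.1.2 gives $M=M_c$ with the stated action.

The compact torus $|y|=|x_1|=\dots=|x_c|=2$ lies in $U$, and its inclusion splits the exact sequence. For a semidirect product $G$ of two abelian groups, with normal factor $M$, we have $\gamma_2G=[G,M]$. Corollary 3.1.4 now gives $\gamma_{k+1}G=(t-1)^kM_c$ for $k\ge1$. This vanishes exactly when $k\ge c$. $\square$

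## 4 Fundamental group of the universal complement

In this section we prove the main theorem. We define $Y_n$ in §4.1 and bound the class of its fundamental group in §4.2. In §4.3 we construct a flat connection on $Y_n$, which detects $UT_n(\mathbb Z)$ in §4.4.

### 4.1 Parallelepipeds of configurations

Let $\mathcal P$ be the set of nonempty subsets of $[n-1]$. Each division of $[n]$ into two nonempty parts has exactly one part in $\mathcal P$. We say that $A\in\mathcal P$ *splits* $S\subset[n]$ if both $S\cap A$ and $S-A$ are nonempty. Let $\mathcal P_S$ be the set of all $A$ which split $S$, and write $\mathcal P_{ab}$ for $\mathcal P_{\{a,b\}}$.

Consider $\mathbb C^d$ with coordinates $y_a$ for $a\in[n]$ and $x_A$ for $A\in\mathcal P$. For a subset $\rho\subset\mathcal P$ put
$$z^\rho_a=y_a+\sum_{A\in\rho,\ A\ni a}x_A,\qquad \ell^\rho_{ab}=z^\rho_a-z^\rho_b.$$
The points $z^\rho\in\mathbb C^n$ are the vertices of a parallelepiped. Moving along its edge $A$ translates the coordinates indexed by $A$ and fixes the others.

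Let $U\subset\mathbb C^d$ be the set where every $z^\rho$ has pairwise distinct coordinates. The form $\ell^\rho_{ab}$ depends only on $\rho\cap\mathcal P_{ab}$. So $U$ is the complement of the arrangement given by the forms
$$\ell^\sigma_{ab}=y_a-y_b+\sum_{A\in\sigma}\pm x_A,\qquad a<b,\quad\sigma\subset\mathcal P_{ab},$$
with sign $+$ if $a\in A$ and $-$ if $b\in A$. These forms are primitive and no two are proportional. We say that $\ell^\sigma_{ab}$ has *type* $\{a,b\}$.

**Lemma 4.1.1.** *Up to signs, every triangle has the form $\{\ell^\rho_{ab},\ell^\rho_{bp},\ell^\rho_{pa}\}$ for distinct $a,b,p$ and a single $\rho\subset\mathcal P$.*

*Proof.* The linear relation in a triangle has three nonzero coefficients. Setting $x=0$ shows that the three types either coincide or are the three pairs in a set $\{a,b,p\}$. In the first case three vertices of the cube $\{0,1\}^{\mathcal P_{ab}}$ would be collinear, which is impossible.

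In the second case the relation is
$$\ell^\sigma_{ab}+\ell^{\sigma'}_{bp}+\ell^{\sigma''}_{pa}=0,\qquad \sigma\subset\mathcal P_{ab},\quad\sigma'\subset\mathcal P_{bp},\quad\sigma''\subset\mathcal P_{pa}.$$
A set $A$ which splits $\{a,b,p\}$ splits exactly two of the three pairs. Since the coefficient of $x_A$ vanishes, $A$ belongs to both or to neither of the two corresponding sets among $\sigma,\sigma',\sigma''$. So we can take $\rho=\sigma\cup\sigma'\cup\sigma''$. $\square$

Now make the substitution
$$x_A=w_A\prod_{a\in A,\ b\in[n]-A}(y_a-y_b).\tag{4.1.2}$$
If $A\in\mathcal P_{ab}$, the right side is divisible by $y_a-y_b$. Therefore
$$\ell^\sigma_{ab}=(y_a-y_b)\,g^\sigma_{ab}(y,w)$$
for a polynomial $g^\sigma_{ab}$ with $g^\sigma_{ab}(y,0)=1$.

**Definition 4.1.3.** We put
$$Y_n=\Big\{(y,w)\in\mathbb C^d\ \Big|\ \prod_{a<b}\ \prod_{\sigma\subset\mathcal P_{ab}}g^\sigma_{ab}(y,w)\ne0\Big\},\qquad G_n=\pi_1(Y_n).$$

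**Lemma 4.1.4.** *The group $G_n$ is the quotient of $\pi_1(U)$ by the normal closure of elements $\mu_{ab}$, $a<b$, where $\mu_{ab}$ is a diagonal loop for the set of hyperplanes of type $\{a,b\}$.*

*Proof.* The forms $y_a-y_b=\ell^\emptyset_{ab}$ do not vanish on $U$. So (4.1.2) identifies $U$ with the complement in $Y_n$ of the irreducible divisors $\{y_a=y_b\}$.

Choose a point with $w=0$ at which $y_a=y_b$ is the only coincidence among the coordinates of $y$. It lies in $Y_n$. Varying $y_a$ gives a disc transverse to $\{y_a=y_b\}$. Under (4.1.2) this disc maps into $\{x=0\}$, where $\ell^\sigma_{pq}=y_p-y_q$. Hence the forms of type $\{a,b\}$ have simple zeros at its centre, and the other forms do not vanish there. Apply Proposition 1.1.1. $\square$

### 4.2 Nilpotency

Let $N_{ab}=N_{ba}\subset G_n$ be the normal subgroup generated by the meridians of all hyperplanes of type $\{a,b\}$. These subgroups generate $G_n$, because $\mathbb C^d$ is simply connected.

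**Proposition 4.2.1.**

1. *Each $N_{ab}$ is abelian.*
2. *If $a\ne b$, then $[N_{ap},N_{bq}]\subset N_{ab}$ for all $p\ne a$ and $q\ne b$.*

*Proof.* 1. We verify the hypothesis of Proposition 2.2.3. Let $\sigma\ne\sigma'$ be subsets of $\mathcal P_{ab}$, and pick $A$ lying in exactly one of them. Define a point $v\in\mathbb C^d$ as follows. Its coordinate $x_A$ is $1$, and its other $x$-coordinates are $0$. Its $y$-part is $-\mathbf 1_A$ if $A\in\sigma$, and $0$ otherwise.

Then $z^\rho(v)=0$ for every $\rho$ with $\rho\cap\mathcal P_{ab}=\sigma$. By Lemma 4.1.1, the form $\ell^\sigma_{ab}$ and all triangles containing it vanish at $v$. On the other hand $\ell^{\sigma'}_{ab}(v)=\pm1$. So $\ell^{\sigma'}_{ab}$ is not in their span.

2. If $p=b$ or $q=a$, the assertion follows from normality. Otherwise delete all hyperplanes of type $\{a,b\}$, and let $U'$ be the complement of the remaining arrangement. The group $G_n/N_{ab}$ is a quotient of $\pi_1(U')$.

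Consider a triangle of the remaining arrangement which contains a form of type $\{b,q\}$. None of its members involves $y_a$, since by Lemma 4.1.1 one of them would then have type $\{a,b\}$. Every form of type $\{a,p\}$ does involve $y_a$. Lemma 2.1.2, applied to $U'$, shows that $N_{ap}$ and $N_{bq}$ commute modulo $N_{ab}$. $\square$

**Corollary 4.2.2.** *The group $G_n$ is nilpotent of class at most $n-1$.*

*Proof.* For $S\subset[n]$ with $|S|\ge2$, let $N_S$ be the intersection of the $N_{ab}$ over all pairs in $S$. We claim that
$$[N_S,N_{pq}]\subset N_{S\cup\{p,q\}}.$$
By normality the left side lies in $N_S\cap N_{pq}$. Suppose $a\in S$ and $p\notin S$. Choose $a'\in S-\{a\}$. Then the left side lies in $[N_{aa'},N_{pq}]\subset N_{ap}$. The same argument applies to $q$, which proves the claim.

If both $p$ and $q$ lie in $S$, the left side is trivial because $N_{pq}$ is abelian. So the subgroups $F_k=\prod_{|S|>k}N_S$ satisfy $[F_k,G_n]\subset F_{k+1}$. Since $F_1=G_n$ and $F_n=1$, we get $\gamma_nG_n=1$. $\square$

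### 4.3 A flat connection

We build a Lie algebra graded by the subsets of $[n]$. It combines a Lie algebra of cycles with a ring of functions on a cube.

Define the *length* of a permutation of $[n]$ as $n$ minus its number of orbits. This is the least number of transpositions needed to write it, so it defines a filtration of the group algebra $\mathbb C[\Sigma_n]$. In the associated graded algebra, the product of two permutations is their usual product if the lengths add, and is zero otherwise.

For $|S|\ge2$ let $\mathfrak h_S$ be the span, in this graded algebra, of the cycles with support $S$. Let $t_{ab}\in\mathfrak h_{\{a,b\}}$ be the transposition of $a$ and $b$.

**Lemma 4.3.1.**

1. *We have $[\mathfrak h_S,\mathfrak h_{S'}]\subset\mathfrak h_{S\cup S'}$, and this bracket is zero unless $|S\cap S'|=1$. So $\mathfrak h=\bigoplus_S\mathfrak h_S$ is a graded Lie algebra, with $\mathfrak h_S$ in degree $|S|-1$.*
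2. *For distinct indices, $[t_{ab},t_{pq}]=0$ and $[t_{ab},t_{ap}+t_{bp}]=0$.*
3. *The bracket $\theta_n=[t_{12},t_{23},\dots,t_{n-1,n}]$ is nonzero.*

*Proof.* 1. Disjoint cycles commute. Two cycles sharing exactly one point multiply to a cycle on the union of their supports, and the lengths add. If $|S\cap S'|\ge2$, the product has length at most $|S\cup S'|-1$. This is less than $(|S|-1)+(|S'|-1)$.

2. These identities hold in $\mathbb C[\Sigma_n]$, and all their terms have length two.

3. Assume inductively that $\theta_k$ is a nonzero combination of cycles with support $[k]$. We have $\theta_{k+1}=\theta_kt_{k,k+1}-t_{k,k+1}\theta_k$, and both terms are nonzero. Every permutation occurring in the second term sends $k+1$ to $k$. None occurring in the first term does. So there is no cancellation. $\square$

Let $R$ be the ring of complex functions on the set of subsets $\rho\subset\mathcal P$. It has a basis $e_\tau$, $\tau\subset\mathcal P$, where $e_\tau(\rho)=1$ if $\tau\subset\rho$ and $e_\tau(\rho)=0$ otherwise. The product is $e_\tau e_{\tau'}=e_{\tau\cup\tau'}$.

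**Definition 4.3.2.** A subset $\tau\subset\mathcal P_S$ is *$S$-complete* if every division of $S$ into two nonempty parts has the form $\{S\cap A,\,S-A\}$ for some $A\in\tau$. Let $R_S$ be the span of the $e_\tau$ with $\tau\subset\mathcal P_S$. Let $J_S\subset R_S$ be the span of those $e_\tau$ for which $\tau$ is not $S$-complete.

Thus $R_S$ consists of the functions depending only on $\rho\cap\mathcal P_S$. The empty set is not $\{a,b\}$-complete, while $\mathcal P$ is $[n]$-complete. Therefore
$$1\in J_{\{a,b\}},\qquad e_{\mathcal P}\notin J_{[n]}.\tag{4.3.3}$$

**Lemma 4.3.4.** *The subspace $\mathfrak k=\bigoplus_S\mathfrak h_S\otimes R_S$ is a Lie subalgebra of $\mathfrak h\otimes R$, and $\mathfrak j=\bigoplus_S\mathfrak h_S\otimes J_S$ is an ideal of $\mathfrak k$.*

*Proof.* The first assertion follows from $\mathcal P_S\cup\mathcal P_{S'}\subset\mathcal P_{S\cup S'}$. For the second, Lemma 4.3.1(1) reduces us to showing that $J_SR_{S'}\subset J_{S\cup S'}$ when $S\cap S'=\{b\}$.

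Let $\tau\subset\mathcal P_S$ and $\tau'\subset\mathcal P_{S'}$. Suppose that no member of $\tau$ induces the division $S=S_1\sqcup S_2$, where $b\in S_2$. Consider the division
$$S\cup S'=S_1\sqcup(S_2\cup S').$$
A set $A$ inducing it also induces $S_1\sqcup S_2$ on $S$, so $A\notin\tau$. It does not split $S'$, so $A\notin\tau'$. Hence $\tau\cup\tau'$ is not $(S\cup S')$-complete. $\square$

Put $\mathfrak g=\mathfrak k/\mathfrak j$. This Lie algebra is graded in degrees $1,\dots,n-1$. For $\sigma\subset\mathcal P_{ab}$ let $\delta^\sigma_{ab}\in R_{\{a,b\}}$ be the indicator function of the condition $\rho\cap\mathcal P_{ab}=\sigma$. Define a $\mathfrak k$-valued form on $U$ by
$$\omega=\sum_{a<b}\ \sum_{\sigma\subset\mathcal P_{ab}}(t_{ab}\otimes\delta^\sigma_{ab})\;d\log\ell^\sigma_{ab}.$$

**Proposition 4.3.5.** *The form $\omega$ is closed and satisfies $[\omega,\omega]=0$. Its image $\bar\omega$, with values in $\mathfrak g_1$, extends holomorphically to $Y_n$.*

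*Proof.* Closedness is clear. Evaluating at $\rho\subset\mathcal P$ turns $\omega$ into the $\mathfrak h$-valued Knizhnik–Zamolodchikov form
$$\sum_{a<b}t_{ab}\,\eta_{ab},\qquad\eta_{ab}=d\log(z_a^\rho-z^\rho_b).$$
Its bracket with itself vanishes by Lemma 4.3.1(2) and Arnold's identity
$$\eta_{ab}\wedge\eta_{bp}+\eta_{bp}\wedge\eta_{pa}+\eta_{pa}\wedge\eta_{ab}=0.$$
This holds for every $\rho$, so $[\omega,\omega]=0$.

In the coordinates $(y,w)$ we have $d\log\ell^\sigma_{ab}=d\log(y_a-y_b)+d\log g^\sigma_{ab}$. The total coefficient of $d\log(y_a-y_b)$ is
$$\sum_\sigma t_{ab}\otimes\delta^\sigma_{ab}=t_{ab}\otimes1,$$
which lies in $\mathfrak j$ by (4.3.3). So $\bar\omega$ is a combination of the forms $d\log g^\sigma_{ab}$, and these are regular on $Y_n$. The extension is closed and flat by continuity. $\square$

### 4.4 The main theorem

**Theorem 4.4.1.** *The group $G_n=\pi_1(Y_n)$ is nilpotent of class $n-1$ and contains $UT_n(\mathbb Z)$. Every finitely generated torsion-free nilpotent group embeds in some $G_n$.*

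*Proof.* Fix values of the $x_A$ which are linearly independent over $\mathbb Q$. On the resulting affine subspace of $\mathbb C^d$ use the coordinates $z_a=z_a^{\mathcal P}$. There $\ell^\sigma_{ab}$ equals $z_a-z_b$ plus a constant, and the constant is zero only for $\sigma=\mathcal P_{ab}$. So a small polydisc $\Delta^n$ in this subspace meets $U$ exactly in the configuration space of $n$ distinct points of $\Delta$.

This gives a homomorphism from the pure braid group to $G_n$. Let $a_i$ be the image of the square of the $i$-th Artin generator. It is a meridian of the hyperplane $\ell^{\mathcal P}_{i,i+1}=0$. We check the three conditions of Lemma 1.2.2.

The normal closure of $a_i$ lies in $N_{i,i+1}$, so it is abelian by Proposition 4.2.1. The relations $[a_i,a_j]=1$ for $|i-j|\ge2$ already hold in the braid group.

For $\sigma=\mathcal P_{ab}$ we have $\delta_{ab}^\sigma=e_{\mathcal P_{ab}}$. Hence
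$$\int_{a_i}\bar\omega=2\pi\sqrt{-1}\;t_{i,i+1}\otimes e_{\mathcal P_{i,i+1}}.$$
Every $A\in\mathcal P$ splits some pair $\{i,i+1\}$, so the product of the functions $e_{\mathcal P_{i,i+1}}$ is $e_{\mathcal P}$. The iterated bracket of these periods is therefore
$$(2\pi\sqrt{-1})^{n-1}\,\theta_n\otimes e_{\mathcal P}.$$
It is nonzero in $\mathfrak g$ by Lemma 4.3.1(3) and (4.3.3). By Proposition 4.3.5 and Lemma 1.3.1, the commutator $[a_1,\dots,a_{n-1}]$ has infinite order in $G_n$.

So the $a_i$ generate a copy of $UT_n(\mathbb Z)$, which has class $n-1$. Together with Corollary 4.2.2, this shows that $G_n$ has class exactly $n-1$. The last assertion follows from Theorem 1.2.1. $\square$

## 5 Applications

We now deduce the three results announced in §0.2.

### 5.1 Plane curves

**Theorem 5.1.1.** *For every $c\ge1$ there is an algebraic curve $C\subset\mathbb C^2$ such that $\pi_1(\mathbb C^2-C)$ is torsion-free and nilpotent of class $c$. Every finitely generated torsion-free nilpotent group embeds in a nilpotent group of the form $\pi_1(\mathbb C^2-C)$.*

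*Proof.* The varieties $X_c$ and $Y_n$ are hypersurface complements in affine spaces. Combine Theorem 1.1.2 with Theorems 3.2.1 and 4.4.1. $\square$

**Remark 5.1.2.** In terms of rational homotopy theory, the $1$-minimal model of a plane curve complement can be finitely generated and still require any prescribed number of stages.

### 5.2 Groups with torsion

We use Serre's theorem [Se] that every finite group acts freely on a simply connected smooth complex projective variety.

**Theorem 5.2.1.** *Every finitely generated nilpotent group embeds in a nilpotent quasi-projective group. Every finitely generated virtually nilpotent group embeds in a virtually nilpotent quasi-projective group.*

*Proof.* Let $\Gamma$ be nilpotent, with torsion subgroup $T$. By Theorem 1.2.1 there is a finite quotient $Q$ of $\Gamma$ into which $T$ injects. Then $\Gamma$ embeds in $\Gamma/T\times Q$, hence in some $G_n\times Q$. This group is nilpotent, and it is quasi-projective by Serre's theorem.

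Now let $\Gamma$ be virtually nilpotent. It has a torsion-free nilpotent normal subgroup $\Gamma_0$ with finite quotient $Q$. By the Kaloujnine–Krasner embedding, $\Gamma\subset\Gamma_0^Q\rtimes Q$. Hence $\Gamma\subset G_n^Q\rtimes Q$ for some $n$.

Let $Q$ act freely on a simply connected smooth projective variety $P$, and on $Y_n^Q$ by permuting the factors. The smooth quasi-projective variety $(Y_n^Q\times P)/Q$ fibres over $P/Q$ with fibre $Y_n^Q$. A diagonal point of $Y_n^Q$ gives a section. So its fundamental group is the virtually nilpotent group $G_n^Q\rtimes Q$. $\square$

### 5.3 An example of weight one

**Theorem 5.3.1.** *Let $E$ be an elliptic curve and $X=X_2(E)$. Then $H^1(X;\mathbb Q)$ is pure of weight one. The group $G=\pi_1(X)$ is torsion-free and nilpotent, of class $3$ and Hirsch length $11$.*

*Proof.* In Proposition 3.1.2 the group $L^3$ has rank $6$, and $M$ has rank $1+1+3=5$. Let $U\subset E^3$ be the complement of the four divisors $D_I$. There is an exact sequence
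$$H_2(E^3)\to\mathbb Z^4\to H_1(U)\to H_1(E^3)\to0.$$
The first map records intersection numbers with the $D_I$, and the second sends the basis to the meridians.

The elliptic curve in $E^3$ defined by a primitive vector $v=(v_0,v_1,v_2)$ has intersection numbers
$$v_0^2,\qquad(v_0+v_1)^2,\qquad(v_0+v_2)^2,\qquad(v_0+v_1+v_2)^2.$$
These four quadratic forms are linearly independent. So the first map has finite cokernel, and the meridians are torsion in $H_1(U)$, hence in $H_1(X)$. Thus $H^1(E^3;\mathbb Q)\to H^1(X;\mathbb Q)$ is an isomorphism, which proves purity.

It also follows that $\gamma_2G$ has finite index in $M$. By Corollary 3.1.4, $\gamma_3G$ has finite index in the nonzero torsion-free group $\mathfrak aM$, and $\gamma_4G\subset\mathfrak a^2M=0$. $\square$

## Appendix A. Computational examples

**Example A.1.** For $c=2$ the module $M_2$ has basis $e_1,e_2,e_{12}$ and $\zeta=(t-1)e_{12}$. The element $\zeta$ is central. The commutators of $u_0,u_1,u_2$ with $e_{12},e_2,e_1$ are the multiples of $\zeta$ given by the unimodular matrix
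$$\begin{pmatrix}1&0&0\\1&1&0\\1&0&1\end{pmatrix}.$$
So $\pi_1(X_2)$ is the integral Heisenberg group of Hirsch length $7$.

The first counterexample to Conjecture 0.1.2 in this family is $X_3$. Since $\deg f_I=2|I|$, it is the complement of a hypersurface of degree $1+6+24=31$ in $\mathbb C^4$. The lower central quotients of its fundamental group are $\mathbb Z^{11}$, $\mathbb Z^4$ and $\mathbb Z$.

**Example A.2.** The lower bound in Theorem 3.2.1 can be checked without Section 2. Consider the graded Lie algebra
$$\Big(\bigoplus_{J\subset[c]}\mathbb C[\xi]/\xi^{|J|}\cdot e_J\Big)\rtimes\mathbb C\langle u_0,\dots,u_c\rangle.$$
Here both factors are abelian, $u_0$ acts by $\xi$, and $u_i$ acts by $\xi e_i$. Let $\delta_I$ be the class of the function equal to $1$ at $I$ and $0$ elsewhere, and put $z_I=y\prod_{i\in I}x_i$. The form
$$u_0\,d\log y+\sum_iu_i\,d\log x_i+\sum_I\delta_I\,d\log(z_I-1)$$
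is flat, because $d\log z_I\wedge d\log(z_I-1)=0$. Its residue along $s=0$ is $\sum_I\delta_I=e_\emptyset=0$, so it is regular on $X_c$.

Apply Lemma 1.3.1 to a meridian of $D_{[c]}$ followed by $c-1$ copies of a small loop around $y=0$. The bracket of the periods is a nonzero multiple of $\xi^{c-1}e_{[c]}$. So the rational class of $\pi_1(X_c)$ is at least $c$.

**Example A.3.** For $n=3$ we have $\mathcal P=\{\{1\},\{2\},\{1,2\}\}$. Take as coordinates on $\mathbb C^6$ the three pairs
$$(y_1,\ y_1+x_{\{1\}}),\qquad(y_2,\ y_2+x_{\{2\}}),\qquad(y_3,\ y_3-x_{\{1,2\}}).$$
The twelve forms $\ell^\sigma_{ab}$ are the differences of two coordinates from different pairs. So $U$ is the chromatic configuration space of $\mathbb C$, in the terminology of [Za], associated with the graph of the octahedron. Its fundamental group maps onto a free group of rank two. After the three divisors of Lemma 4.1.4 are added, the group becomes nilpotent of class two.
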